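\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}
\theoremstyle{remark}
\newtheorem*{cl}{Claim}
\newtheorem{st}{Step}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Af}{\mathbb{A}_{F,f}}
\newcommand{\Ml}{M^{loc}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Ramified unitary groups and the congruence subgroup problem for $\Sp(n-1,1)$}
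\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
An integral model of a Shimura variety serves to carry questions about the generic fiber over to characteristic $p$. For this one has to understand its singularities. Consider a unitary group of signature $(n-1,1)$ at an odd ramified prime, with the stabilizer of a self-dual lattice as level. Pappas \cite{Pappas} constructed a flat model with isolated singularities. Kr\"amer \cite{Kr} resolved them and computed the semisimple trace of Frobenius, and Muller \cite{Mu} determined the nearby cycles with $\overline{\Q}_\ell$-coefficients. The basic locus was described by Rapoport, Terstiege and Wilson \cite{RTW}. In this work we use the model to study finite coverings, that is, subgroups of finite index in arithmetic groups.

Let $G$ be a simply connected almost simple group over a number field $F$. The congruence subgroup problem asks for the kernel $C(G)$ of the map from the arithmetic completion of $G(F)$ to its congruence completion. Serre \cite{Se} conjectured that $C(G)$ is infinite in real rank one. For the lattices in $\SU(n-1,1)$ defined by hermitian forms this follows from a theorem of Kazhdan \cite{Kaz}. The lattices in the quaternionic group $\Sp(n-1,1)$, $n\geq3$, behave differently. They have property (T), and they are superrigid and arithmetic \cite{Co,GS}. If a cocompact one had finite congruence kernel, there would be a hyperbolic group which is not residually finite (cf.\ \cite{Lub}). Property (T) shows that a congruence subgroup has finite abelianization, but it does not tell whether the abelian quotients are defined by congruences. To our knowledge even this question is open. We answer it at all odd primes and for all levels.

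The following theorem is our main result. The objects in (i) and (ii) are defined in section \ref{global}. They depend on a totally real field $F\neq\Q$, an odd prime $p$ which splits completely in $F$, and a CM extension of $F$ which is ramified at one place $v\mid p$ and split at the other places above $p$.

\begin{theo}
Let $n\geq5$.
\begin{enumerate}
\item[(i)] The fundamental group of a connected component of the geometric special fiber of Pappas' model acts faithfully on the \'etale Tate module of the universal abelian scheme.
\item[(ii)] Let $\Gamma\subset\SU(n-1,1)$ be a congruence subgroup with self-dual level at $v$. Then every homomorphism from $\Gamma$ to a finite group of order prime to $2p$ is trivial on a congruence subgroup.
\item[(iii)] Let $\Gamma\subset\Sp(n-1,1)$ be any cocompact congruence lattice. Then every homomorphism from $\Gamma$ to a finite group of odd order is trivial on a congruence subgroup. Equivalently, the congruence kernel has no nontrivial finite quotient of odd order.
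\end{enumerate}
\end{theo}

Part (iii) has no hypothesis on the level or on the ramification of the quaternion algebra. It determines $H_1(\Gamma,\Z)$ up to a finite $2$-group. It does not settle Serre's conjecture for these lattices, because we prove nothing about quotients of even order. Some exception at $2$ is necessary, since the metaplectic extension gives a quotient of $C(G)$ of order two \cite{PR1}.

The proof has several steps. Kr\"amer's resolution shows that cyclic coverings of degree prime to $2p$ specialize to the special fiber (sections \ref{local} and \ref{global}). The basic locus is the quotient of a simply connected scheme by an $S$-arithmetic group of higher rank, for which the congruence subgroup property is known (section \ref{basic}). A sequence of Hasse invariants shows that the basic locus carries the whole fundamental group (section \ref{special}). Quaternionic hyperbolic manifolds are not Shimura varieties, but they contain complex hyperbolic submanifolds attached to infinitely many CM fields. A hyperspecial subgroup of $\Sp_{2n}(\Q_p)$ contains the stabilizer of a self-dual lattice in a ramified unitary group. We may therefore choose $p$ after $\Gamma$ and its quotient are given, and this leads to (iii) in section \ref{quat}.

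The link between supersingular points, fundamental groups and the congruence subgroup property goes back to Ihara's work on modular curves \cite{Ih}. Our Hasse invariants imitate those of the height stratification for K3 surfaces \cite{GK}. Proving centrality by restriction to the stabilizer of a vector is an idea of Kneser \cite{Kn}; for rank one compare \cite{RV}.

\section{The local model}\label{local}
Let $p$ be an odd prime and $k=\overline{\mathbb{F}}_p$. Let $R$ be the ring of integers of a ramified quadratic extension of $\Q_p$, with a uniformizer $\pi$ such that $\overline{\pi}=-\pi$. Denote by $\breve R$ its completed maximal unramified extension. Let $(\Lambda,h)$ be a self-dual hermitian $R$-lattice of rank $n\geq3$, and write $\Pi$ for the action of $\pi$ on it. The alternating form $\langle\;,\;\rangle=\Tr(\pi^{-1}h)$ is perfect.

\begin{df}
Let $\Ml$ be the $\breve R$-scheme whose $S$-valued points are the $\Pi$-stable Lagrangian subbundles $\F\subset\Lambda\otimes_{\Z_p}\OO_S$ such that $\Pi|\F$ has characteristic polynomial $(T+\pi)^{n-1}(T-\pi)$ and
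\[
\textstyle\bigwedge^2(\Pi+\pi|\F)=0\,,\qquad\bigwedge^n(\Pi-\pi|\F)=0\,.
\]
\end{df}

Up to isomorphism $\Ml$ depends only on $R$ and $n$. Denote by $y$ the point $\Pi(\Lambda\otimes k)$. At all other points of the special fiber, $\Pi|\F$ has rank one.

\begin{thm}[Pappas, Kr\"amer]\label{kraemer}
$\Ml$ is flat over $\breve R$ and smooth outside $y$. There is a proper morphism $\mathcal{M}\to\Ml$ from a strictly semistable scheme which is an isomorphism outside $y$. The special fiber of $\mathcal{M}$ has two components $Z_1,Z_2$, both of dimension $n-1$. The fiber over $y$ is $Z_1\simeq\mathbb{P}^{n-1}$, and $\mathcal{Q}=Z_1\cap Z_2$ is a smooth quadric in $Z_1$.
\end{thm}
\begin{proof}
See \cite{Pappas}, theorem 4.5, and \cite{Kr}, section 4.
\end{proof}

\begin{cor}\label{nearby}
The special fiber of $\Ml$ is geometrically unibranch. If $\ell\nmid2p$ is a prime, then $R^0\Psi(\Z/\ell)=\Z/\ell$ and $R^1\Psi(\Z/\ell)=0$.
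\end{cor}
\begin{proof}
The smooth variety $Z_2$ maps properly and birationally onto the special fiber, with connected fibers. This gives the first assertion. The second has to be checked only at $y$. By semistability, the nearby cycles of $\mathcal{M}$ restrict on $Z_1$ to $Rj_*\Z/\ell$, where $j$ is the inclusion of $Z_1\setminus\mathcal{Q}$. Proper base change yields
\[
R^i\Psi(\Z/\ell)_y=H^i(\mathbb{P}^{n-1}\setminus\mathcal{Q},\Z/\ell)\,.
\]
For $i=0$ this is $\Z/\ell$. For $i=1$ it is the kernel of the Gysin map $H^0(\mathcal{Q})(-1)\to H^2(\mathbb{P}^{n-1})$, which is multiplication by $2$.
\end{proof}

\section{The global model}\label{global}
Let $F\neq\Q$ be a totally real field and $E/F$ a CM extension. Let $p$ be an odd prime which splits completely in $F$. We assume that one place $v\mid p$ of $F$ ramifies in $E$ and that all other places above $p$ split in $E$. Let $(W,h)$ be a hermitian $E$-space of dimension $n\geq5$, of signature $(n-1,1)$ at one real place $\infty_0$ and definite at the others. Set $H=\SU(W)$. We assume that $W_v$ contains a self-dual lattice $L_v$, and we denote its stabilizer in $H(F_v)$ by $K_v$.

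\begin{df}
A congruence subgroup of $H(F)$ has \emph{self-dual level at $v$} if it contains $H(F)\cap(K_v\times K^v)$ for some such $L_v$ and some compact open subgroup $K^v\subset H(\Af^v)$.
\end{df}

Choose a totally imaginary $\xi\in E$ of valuation $-1$ at $v$, and set $\psi=\Tr_{E/\Q}(\xi h)$. Extend $L_v$ to an $\OO_E$-lattice $L$ which is integral for $\psi$ and self-dual for $\psi$ at $p$. Fix an embedding $\overline{\Q}\to\overline{\Q}_p$ under which $\infty_0$ induces $v$, and a neat level away from $p$. These data define a PEL moduli scheme (\cite{RZ}, chapter 6). Let $\A$ be the closure of the generic fiber in its base change to $\breve R$, where $R=\OO_{E_v}$. Denote the universal abelian scheme by $A$ and the determinant of its Hodge bundle by $\omega$.

If $w=u\overline u$ is a place above $p$ other than $v$, the signature condition forces one of $A[u^\infty]$, $A[\overline u^\infty]$ to be \'etale and the other to be of multiplicative type. These places do not contribute to the local model. Hence $\A$ is \'etale locally isomorphic to $\Ml$ (\cite{RZ}, chapter 3).

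The scheme $\A$ is proper. Indeed, the toric part of a semistable degeneration of $A$ has a Lie algebra which is free over $\OO_E\otimes k$. If $A[u^\infty]$ is \'etale, then the $u$-part of this Lie algebra vanishes, so the torus is trivial. As $\A$ is finite over a Siegel moduli scheme, $\omega$ is ample (cf.\ \cite{FC}, chapter V).

\begin{df}
The \emph{\'etale Tate module} is the local system $\mathcal{T}=\prod_uT_uA$ on $\A$, where $u$ runs through all finite places of $E$ for which $A[u^\infty]$ is \'etale. For $N\geq1$ let $\A(N)\to\A$ be the finite \'etale covering of trivializations of $\mathcal{T}/N\mathcal{T}$.
\end{df}

Every finite place $w\neq v$ of $F$ lies under such a place $u$. One component of the complex fiber of $\A$ is a ball quotient $\Gamma_0\backslash\mathbb{B}^{n-1}$. The elements of $\Gamma_0$ have similitude factor $1$, and their determinants are roots of unity. By neatness $\Gamma_0\subset H(F)$. The components of $\A(N)$ above this ball quotient correspond to congruence subgroups $\Gamma_0(N)$. They are cofinal among the congruence subgroups with self-dual level at $v$ for the lattice $L_v$.

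Properness and corollary \ref{nearby} give isomorphisms
\begin{equation}\label{spec}
H^1(\A(N)_k,\Z/\ell)\simeq H^1(\A(N)_{\overline\eta},\Z/\ell)\qquad(\ell\nmid2p)\,,
\end{equation}
which are compatible with change of $N$.

\section{The basic locus}\label{basic}
Let $B\subset\A_k$ be the reduced closed subscheme on which $A[v^\infty]$ is isoclinic. We call a connected $k$-scheme simply connected if all its finite \'etale coverings are trivial.

For a symplectic $\mathbb{F}_p$-space $V$ of dimension $2m$, with Frobenius $\sigma$ on $V\otimes k$, set
\[
S_V=\{U\subset V\otimes k\text{ Lagrangian}\mid\dim(U\cap\sigma U)\geq m-1\}\,.
\]
If $J\subset V$ is an isotropic subspace, the $U$ which contain $J$ form a copy of $S_{J^\perp/J}$. Denote by $\partial S_V$ the union of these subvarieties for $J\neq0$.

Let $\N$ be the reduced scheme underlying the height zero part of the Rapoport--Zink space of $A_x[v^\infty]$, where $x\in B(k)$. There is an associated hermitian $E_v$-space $C$ of dimension $n$. A lattice $\Lambda\subset C$ is called a vertex lattice if $\pi\Lambda\subset\Lambda^\sharp\subset\Lambda$, where $\Lambda^\sharp$ is the dual lattice. Then $\Lambda/\Lambda^\sharp$ is a symplectic space.

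\begin{thm}[Rapoport, Terstiege, Wilson]\label{rtw}
$S_V$ is a normal irreducible projective variety of dimension $m$, and $S_V\setminus\partial S_V$ is a Deligne--Lusztig variety for a Coxeter element. The scheme $\N$ is a locally finite union of closed subvarieties $\N_\Lambda\simeq S_{\Lambda/\Lambda^\sharp}$, indexed by the vertex lattices. The set $\N_\Lambda\cap\N_{\Lambda'}$ equals $\N_{\Lambda\cap\Lambda'}$ if $\Lambda\cap\Lambda'$ is a vertex lattice, and is empty otherwise.
\end{thm}
\begin{proof}
See \cite{RTW}, sections 5 and 6.
\end{proof}

\begin{pro}\label{sc}
The schemes $S_V$ and $\N$ are simply connected.
\end{pro}
\begin{proof}
For $S_V$ we use induction on $m$. If $m\leq1$, it is a point or a projective line.

Let $m=2$. The equation $\langle x,\sigma x\rangle=0$ defines a smooth surface $\Sigma\subset\mathbb{P}^3$. By the Lefschetz theorem and purity, $\Sigma\setminus\Sigma(\mathbb{F}_p)$ is simply connected. Sending $x$ to the span $U$ of $x$ and $\sigma x$ defines a morphism from this surface to $S_V$. If $U\neq\sigma U$, the line $U\cap\sigma U$ determines $x$. Hence the morphism is dominant and generically radicial. As $S_V$ is normal, the induced map on fundamental groups is surjective.

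Let $m\geq3$, and let $Y\to S_V$ be a connected finite \'etale covering. Then $Y$ is irreducible. The variety $S_V\setminus\partial S_V$ is affine \cite{Lus}, and so is its preimage in $Y$. In an irreducible projective variety of dimension at least two, the complement of a nonempty affine open subset is connected (\cite{Ha}, II.6.2). Hence the preimage of $\partial S_V$ in $Y$ is connected. The poset of nonzero isotropic subspaces of $V$ is a spherical building of dimension $m-1\geq2$, so it is simply connected. By induction and lemma \ref{nerve} below, $\partial S_V$ is simply connected. Thus $Y$ has degree one.

Finally, chains of vertex lattices correspond to self-dual periodic lattice chains in $C$. The realization of the poset of vertex lattices is therefore homeomorphic to the Bruhat--Tits building of $\SU(C)$ (cf.\ \cite{RTW}, section 3), which is contractible. Lemma \ref{nerve} applies to $\N$.
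\end{proof}

\begin{lem}\label{nerve}
Let a $k$-scheme $Z$ be a locally finite union of simply connected closed subvarieties $Z_a$, where $a$ runs through a poset $\mathcal{P}$ and $Z_a\subset Z_b$ for $a\leq b$. Assume that for each point $z$ there is a least $a$ with $z\in Z_a$. If the realization of $\mathcal{P}$ is connected and simply connected, then $Z$ is simply connected.
\end{lem}
\begin{proof}
Clearly $Z$ is connected. Given a finite \'etale covering, its sets of sections over the $Z_a$ form a local system on $\mathcal{P}$, and this local system is constant. We obtain trivializations over the $Z_a$ which agree at every point of $Z_a\cap Z_b$. By local finiteness they partition the covering into finitely many closed subsets, each of degree one over $Z$.
\end{proof}

\begin{thm}[Rapinchuk, Tomanov; Prasad--Rapinchuk]\label{csp}
Let $W'$ be a hermitian $E$-space of dimension at least $4$ such that $\SU(W')$ has rank at least two over $F_v$. Let $S$ consist of $v$ and the archimedean places. Then every $S$-arithmetic subgroup of $\SU(W')(F)$ contains an $S$-congruence subgroup.
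\end{thm}
\begin{proof}
The $S$-congruence kernel is central by \cite{Ra,To}; see also the survey \cite{PR2}. The group of rational points is perfect (\cite{PlR}, chapter 9), so the kernel is dual to the metaplectic kernel. The latter vanishes because $S$ contains a finite place at which the group is isotropic \cite{PR1}.
\end{proof}

\begin{cor}\label{basicfaith}
If $B_0$ is a connected component of $B$, then $\pi_1(B_0)$ acts faithfully on $\mathcal{T}$.
\end{cor}
\begin{proof}
Choose $x\in B_0(k)$. By the uniformization theorem (\cite{RZ}, theorem 6.30) we have $B_0=\Delta\backslash\N$, where $\Delta$ is a group of $E$-linear self-quasi-isogenies of $A_x$ acting freely. Here we use that $\N$ is connected and that the other places above $p$ contribute only discrete factors to the Rapoport--Zink space.

The algebra $\mathrm{End}^0_E(A_x)$ is central simple of degree $n$ over $E$. It is split at all places; at $v$ it is $\mathrm{End}(C)$. With its Rosati involution it therefore comes from a totally definite hermitian space $W'$ of dimension $n$. As in section \ref{global}, neatness shows that $\Delta\subset\SU(W')(F)$. It is the intersection of this group with a compact open subgroup of $\SU(W')(\Af^v)$. Since $n\geq5$, the rank at $v$ is at least two.

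By proposition \ref{sc}, $\pi_1(B_0)$ is the profinite completion of $\Delta$. The universal quasi-isogeny trivializes $\mathcal{T}$ over $\N$, and the monodromy is the natural action of $\Delta$ on $\mathcal{T}_x$. This action defines the $S$-congruence topology on $\Delta$. Now apply theorem \ref{csp}.
\end{proof}

\section{The fundamental group of the special fiber}\label{special}
We say that a $k$-scheme of finite type is \emph{$d$-connected} if it is nonempty, its irreducible components have dimension greater than $d$, and the complement of every closed subset of dimension less than $d$ is connected.

\begin{lem}\label{conn}
Let $\overline Y$ be a reduced projective $k$-scheme with an ample line bundle $\mathcal{L}$, and let $Y\subset\overline Y$ be a dense open subscheme with finite complement. If $Y$ is $d$-connected with $d\geq2$, then the zero set of any $s\in H^0(Y,\mathcal{L})$ is $(d-1)$-connected.
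\end{lem}
\begin{proof}
Let $j\colon Y\to\overline Y$ be the inclusion. All components have dimension at least two, so $j_*\OO_Y$ is contained in the normalization of $\OO_{\overline Y}$. After replacing $\overline Y$ by the spectrum of this finite algebra, $s$ extends to $\overline Y$. The scheme $\overline Y$ is $d$-connected. By Grothendieck's connectedness theorem (\cite{SGA2}, XIII.2.3), the zero set of $s$ in $\overline Y$ is $(d-1)$-connected. Since $d-1\geq1$, it remains so when finitely many points are removed.
\end{proof}

\begin{thm}\label{pi1}
Let $X$ be a connected component of $\A_k$. Then $\pi_1(X)$ acts faithfully on $\mathcal{T}$.
\end{thm}
\begin{proof}
Let $X^\circ\subset X$ be the complement of the finitely many points which correspond to $y$. We will show that $B\cap X^\circ$ is cut out of $X^\circ$ by $\lfloor n/2\rfloor$ successive sections of powers of $\omega$.

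\setcounter{st}{0}
\begin{st}
Let $\mathcal{D}$ be the $v$-part of $H^1_{dR}(A/X^\circ)$ and let $\F\subset\mathcal{D}$ be the Hodge filtration. The bundle $\mathcal{V}=\mathcal{D}/\Pi\mathcal{D}$ carries the perfect symmetric form $\langle\Pi a,b\rangle$. Since $\Pi|\F$ has rank one, the image $\mathcal{I}$ of $\F$ in $\mathcal{V}$ is a line subbundle. Since $\F$ is Lagrangian,
\begin{equation}\label{perp}
\F\cap\Pi\mathcal{D}=\Pi\mathcal{I}^\perp\,.
\end{equation}
Now $\mathcal{V}/\mathcal{I}^\perp\simeq\mathcal{I}^{-1}$, so $\det\F\simeq\mathcal{I}^2\otimes\det\mathcal{V}$. The square of $\det\mathcal{V}$ is trivial. The other factors of $\omega$ come from $p$-divisible groups of multiplicative type and are of finite order. Hence $\mathcal{I}^{2a}\simeq\omega^a$ on $X^\circ$ for some $a>0$.
\end{st}

\begin{st}
Over the perfection of $X^\circ$ let $M$ be the contravariant Dieudonn\'e module of $A[v^\infty]$, with its semilinear Frobenius $\Phi$. Then $M/pM=\mathcal{D}$, and the kernel of $\Phi$ on $M/pM$ is $\F$. Set
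\[
M'=\{m\in M\mid\Phi m\in\Pi M\}\,,\qquad\theta=\Pi^{-1}\Phi\,.
\]
An element $m$ lies in $M'$ if and only if $\Pi m$ reduces into $\F$. By (\ref{perp}) we have $M/M'=\mathcal{I}^{-1}$. For $i\geq1$ let $X_i\subset X^\circ$ be the set of points at which
\[
\Pi\theta^jM\subset M\qquad\text{for }1\leq j\leq i\,.
\]
Note that $X_1=X^\circ$.

\begin{cl}
$X_i$ is closed, and $X_{i+1}$ is the zero set of a section of a positive power of $\omega$ on the reduced scheme $X_i$.
\end{cl}

Assume that $X_i$ is closed. Over a perfect ring, divisibility of an element of $M$ by a power of $\Pi$ can be tested at points. Hence $\Pi\theta^i$ is a semilinear endomorphism of $M$ over the perfection of $X_i$. It commutes with $\Phi$ and $\Pi$, so it preserves $M'$. It induces a $p^i$-linear endomorphism of $\mathcal{I}^{-1}$, that is, a section $h_i$ of $\mathcal{I}^{p^i-1}$. At a given point, $h_i$ vanishes if and only if $\Pi\theta^iM\subset M'$, which means $\Pi\theta^{i+1}M\subset M$. A power of $h_i$ descends to $X_i$. The claim follows from step 1 by induction on $i$.
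\end{st}

\begin{st}
Set $m=\lfloor n/2\rfloor$. We show that $X_{m+1}\subset B$. At a $k$-point, $\theta$ is a semilinear bijection of an $n$-dimensional vector space over $\breve R[1/p]$. We normalize its slopes so that $\pi$ has valuation one. Because of the polarization they are symmetric about $0$.

Suppose that the point lies in $X_i\setminus X_{i+1}$. Then $\Pi\theta^i$ preserves $M$ and is bijective on $M/M'$, so the smallest slope of $\theta$ is $-1/i$. The slopes $-1/i$ and $1/i$ both have multiplicity at least $i$, hence $2i\leq n$. Consequently a point of $X_{m+1}$ lies in every $X_i$. At such a point the powers of $\theta$ are bounded. All slopes are then nonnegative, hence zero, and the point lies in $B$.
\end{st}

\begin{st}
Let $Y\to X$ be a connected finite \'etale covering. By corollary \ref{nearby}, $Y$ is irreducible of dimension $n-1$. The preimage of $X_1$ is therefore $(n-2)$-connected. As $n\geq5$, we have $n-2-m\geq1$, and we can apply lemma \ref{conn} $m$ times. We conclude that the preimage of $X_{m+1}$ in $Y$ is nonempty and connected.

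Since $Y$ was arbitrary, $\pi_1(X_{m+1})\to\pi_1(X)$ is surjective. Let $B_0$ be the connected component of $B$ which contains $X_{m+1}$. Then $\pi_1(B_0)\to\pi_1(X)$ is surjective as well. Its composition with the monodromy representation on $\mathcal{T}$ is injective by corollary \ref{basicfaith}. Hence $\pi_1(X)$ acts faithfully.\qedhere
\end{st}
\end{proof}

\begin{cor}\label{unitary}
Let $\Gamma\subset H(F)$ be a congruence subgroup with self-dual level at $v$. The kernel of any homomorphism from $\Gamma$ to a finite group of order prime to $2p$ is a congruence subgroup with self-dual level at $v$.
\end{cor}
\begin{proof}
Groups of odd order are solvable (Feit--Thompson). By induction it suffices to treat a homomorphism $c\colon\Gamma\to\Z/\ell$ with $\ell\nmid2p$ prime. Choose $N$ with $\Gamma_0(N)\subset\Gamma$. Then $c$ defines a cohomology class on one component of $\A(N)_{\overline\eta}$, which we extend by zero. By (\ref{spec}) it comes from $\A(N)_k$. By theorem \ref{pi1} it vanishes on $\A(N')_k$ for some multiple $N'$ of $N$. Hence $c$ vanishes on $\Gamma_0(N')$.
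\end{proof}

\section{Congruence subgroups of $\Sp(n-1,1)$}\label{quat}
Let $F\neq\Q$ be totally real and let $D$ be a totally definite quaternion algebra over $F$. Let $V$ be a right $D$-vector space of dimension $n\geq5$, with a hermitian form $h$ of signature $(n-1,1)$ at one real place and positive definite at the others. Its isometry group $G$ is simply connected of type $C_n$. By \cite{Co,GS} and the classification of such groups, every cocompact lattice in $\Sp(n-1,1)$ has a conjugate which is commensurable with the arithmetic subgroups of some $G(F)$.

Fix an odd prime $\ell$. For an $F$-subgroup $G'\subset G$ set
\[
\mathcal{H}(G')=\varinjlim_\Gamma\Hom(\Gamma,\Z/\ell)\,,
\]
where $\Gamma$ runs through the congruence subgroups of $G'(F)$. Then $\mathcal{H}(G)$ is the group of continuous homomorphisms $C(G)\to\Z/\ell$. We have to show that it vanishes.

\begin{df}
A \emph{complex form} of $V$ consists of a quadratic \'etale subalgebra $E\subset D$ and a free $E$-submodule $W\subset V$ such that $W\otimes_ED=V$ and $h(W,W)\subset E$. We use the same term over the completions of $F$.
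\end{df}

A complex form gives a subgroup $\SU(W)\subset G$. Over $F$ the algebra $E$ is a CM field, and $W$ has the same signatures as $V$. Fix a vector $e\in V$ for which $a=h(e,e)$ is totally positive, and let $G_e$ be its stabilizer.

\begin{pro}\label{inj}
The restriction map $\mathcal{H}(G)\to\mathcal{H}(G_e)$ is injective.
\end{pro}
\begin{proof}
Represent an element of the kernel by $c\colon\Gamma\to\Z/\ell$. After shrinking $\Gamma$ we may assume that $\Gamma=G(F)\cap\prod_wK_w$ and that $c$ vanishes on $\Gamma\cap G_e(F)$.

Choose a maximal order $\OO_D$ and an $\OO_D$-lattice $\Lambda\subset V$. Let $\Sigma_0$ be a finite set of finite places, containing those above $2\ell$, such that the following holds for $w\notin\Sigma_0$: the algebra $D_w$ is split, $\Lambda_w$ is self-dual with stabilizer $K_w$, we have $e\in\Lambda_w$, and $a$ is a unit. Choose a prime $p$ which splits completely in $F$ and lies under no place of $\Sigma_0$, and choose $v\mid p$. Set $\Sigma=\Sigma_0\cup\{w\mid p\}$.

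We will show that $c(\gamma)=0$ whenever $\gamma e$ satisfies certain open conditions at $\Sigma$.

\setcounter{st}{0}
\begin{st}
For $w\in\Sigma$ we define \emph{admissible} complex forms $(E_w,W_w)$ of $V_w$. They have to contain $e$. If $w=v$, we also require that $E_v$ is a ramified field and that $K_v$ contains the stabilizer in $\SU(W_v)$ of a self-dual lattice. If $w\mid p$ and $w\neq v$, we also require that $E_w$ is split.

Admissible forms exist. For $w\mid p$ choose $E_w$ of the required type with $\OO_{E_w}\subset\OO_{D,w}$, and take the $E_w$-span of an orthogonal basis of $\Lambda_w$ which begins with $e$. For $w\in\Sigma_0$ take any $E_w$ and any orthogonal basis of $V_w$ which begins with $e$.

\begin{cl}
For $w\in\Sigma$ there is a nonempty open subset $\Omega_w\subset K_we$ such that every $x\in\Omega_w$ has the following properties.
\begin{enumerate}
\item[(a)] The element $t=h(e,x)$ is not in $F_w$, and $\Nrd(t)\neq a^2$.
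\item[(b)] We have $x=g^\ell e$ for some admissible $W_w$ and some $g\in K_w\cap\SU(W_w)$.
\end{enumerate}
\end{cl}

Fix one admissible form $(E_0,W_0)$ and let $G_1\subset G$ be the stabilizer of the line $eD$. Suppose that $\kappa\in K_w\cap G_1(F_w)$ and $\kappa e=eu$. Then $(uE_0u^{-1},\kappa W_0u^{-1})$ is admissible, and its special unitary group is $\kappa\SU(W_0)\kappa^{-1}$. Consider the morphism
\[
G_1\times\SU(W_0)\longrightarrow\{x\mid h(x,x)=a\}\,,\qquad(\kappa,g)\longmapsto\kappa g^\ell\kappa^{-1}e\,.
\]
Its composition with $x\mapsto h(e,x)$ is $(\kappa,g)\mapsto u\,h(e,g^\ell e)\,u^{-1}$. The values $h(e,g^\ell e)$ are Zariski dense in $E_0$, so this composition has dense image in $D_w$. Moreover, the image of our morphism is stable under $G_e$, and by Witt's theorem $G_e$ is transitive on a general fiber of $x\mapsto h(e,x)$. Hence the morphism is dominant, and so it is smooth on a dense open subset. The image of the pairs with both entries in $K_w$ therefore contains a nonempty open set. Condition (a) is Zariski open and dense. This proves the claim.
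\end{st}

\begin{st}
Let $\gamma\in\Gamma$ be such that $x=\gamma e$ lies in $\Omega_w$ for all $w\in\Sigma$. Set $t=h(e,x)$ and $E=F(t)$. By (a), $E$ is a quadratic field and $P=eD+xD$ is a nondegenerate plane. For $w\in\Sigma$ choose $W_w$ as in (b). It contains $e$ and $x$, so its quadratic algebra is $E\otimes_FF_w$.

\begin{cl}
After changing the $W_w$ subject to (b), there is a complex form $(E,W)$ of $V$ containing $e$ and $x$ such that
\begin{enumerate}
\item[(c)] $W\otimes_FF_w=W_w$ for all $w\in\Sigma$;
\item[(d)] for every finite $w\notin\Sigma$ there is a vector $z\in W\cap\Lambda_w$ which is orthogonal to $P$ and satisfies $h(z,z)=a$.
\end{enumerate}
\end{cl}

A nondegenerate hermitian space of dimension at least two over a $p$-adic quadratic \'etale algebra represents every nonzero scalar. For $w\in\Sigma$ the space $W_w\cap P^\perp$ has dimension $n-2\geq3$. It therefore has an orthogonal basis $z_{1,w},\dots,z_{n-2,w}$ whose first two vectors have norm $a$. We now choose an orthogonal $D$-basis $z_1,\dots,z_{n-2}$ of $P^\perp$, one vector at a time.

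Let $T_1$ be the finite set of places outside $\Sigma$ at which $a^2-\Nrd(t)$ is not a unit. Choose $z_1\in P^\perp$ of norm $a$, close to $z_{1,w}$ for $w\in\Sigma$, and lying in $\Lambda_w$ for $w\in T_1$. The condition at $T_1$ can be met locally by lemma \ref{unit} below, applied to $\Lambda_w\cap e^\perp$ and the projection of $x$. The quadric of vectors of norm $a$ has a rational point by the Hasse--Minkowski theorem, and so it satisfies weak approximation. If the approximation is close enough, then for $w\in\Sigma$ we have $z_1=\kappa_wz_{1,w}$, where $\kappa_w\in K_w$ fixes $P$ pointwise. Replace $W_w$ and its basis by their images under $\kappa_w$. This preserves (b), and now $z_1=z_{1,w}$.

Let $T_2$ be the finite set of places outside $\Sigma$ at which $z_1\notin\Lambda_w$. It is disjoint from $T_1$. For $w\in T_2$ the lattice $\Lambda_w\cap P^\perp$ is thus self-dual of rank $n-2\geq3$, and lemma \ref{unit} applies to it and to $z_1$. In the same way as before we find $z_2\in(P+z_1D)^\perp$ of norm $a$ which lies in $\Lambda_w$ for $w\in T_2$, and we arrange that $z_2=z_{2,w}$ for $w\in\Sigma$.

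For $i\geq3$ choose $z_i$ orthogonal to $P$ and to the earlier vectors, and close to $z_{i,w}$ for $w\in\Sigma$. Then an $F_w$-multiple of $z_i$ equals $\kappa_wz_{i,w}$, where $\kappa_w\in K_w$ fixes $P$ and the earlier vectors. We apply $\kappa_w$ again.

Let $W$ be the $E$-span of $e,x,z_1,\dots,z_{n-2}$. Then (c) holds, and (d) holds with $z=z_1$ or $z=z_2$.
\end{st}

\begin{st}
Set $H=\SU(W)$ and $K_H=\prod_w(K_w\cap H(F_w))$. By (c), the data $(E,W,p,v)$ satisfy the assumptions of section \ref{global}, and $\Gamma\cap H(F)$ has self-dual level at $v$. By corollary \ref{unitary} and strong approximation, the restriction of $c$ to $\Gamma\cap H(F)$ extends to a continuous homomorphism
\[
\chi\colon K_H\longrightarrow\Z/\ell\,.
\]
We construct an element $(\gamma_w)\in\ker\chi$ with $\gamma_we=x$ for all $w$. For $w\in\Sigma$ let $\gamma_w$ be the $\ell$-th power in (b). For $w\notin\Sigma$ take $z$ as in (d) and set $\gamma_w=\rho_2\rho_1$, where
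\[
\rho_1\colon e\mapsto z,\ z\mapsto-e\,,\qquad\rho_2\colon z\mapsto x,\ x\mapsto-z\,,
\]
and each $\rho_i$ is the identity on the orthogonal complement of its two vectors. Both lie in $H(F)$. They preserve $\Lambda_w$, because $e,x,z$ lie in $\Lambda_w$ and have unit norm. As they have order $4$ and $\ell$ is odd, $(\gamma_w)$ lies in $\ker\chi$.

By Witt's theorem some element of $H(F)$ maps $e$ to $x$. The stabilizer of $e$ in $H$ has signature $(n-2,1)$ at one real place, so it satisfies strong approximation. Since $\ker\chi$ is open, there is an element $\gamma'\in H(F)\cap\ker\chi$ with $\gamma'e=x$. Then $\gamma'\in\Gamma$ and $c(\gamma')=0$. Moreover $\gamma'^{-1}\gamma\in\Gamma\cap G_e(F)$. It follows that $c(\gamma)=0$.
\end{st}

The elements $\gamma$ considered in step 2 form a subset of $\Gamma$ which is open for the congruence topology. It is nonempty by strong approximation for $G$. Hence $\ker c$ contains a congruence subgroup.
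\end{proof}

\begin{lem}\label{unit}
Suppose that $D_w$ is split and that $a$ is a unit at $w$. Let $\Lambda'$ be a self-dual hermitian $\OO_{D,w}$-lattice of rank $r\geq3$ and let $b\in\Lambda'\otimes F_w$. Then $\Lambda'$ contains a vector of norm $a$ which is orthogonal to $b$.
\end{lem}
\begin{proof}
By Morita equivalence, the vectors of $\Lambda'$ are the pairs of vectors in a unimodular symplectic lattice of rank $2r$. The norm of a pair is its symplectic product, and two pairs are orthogonal if their spans are. The orthogonal complement of the pair $b$ is a direct summand of rank at least $2r-2>r$. Its reduction is not totally isotropic. Hence it contains two vectors whose product is a unit, and we can rescale one of them.
\end{proof}

Conjugation defines an action of $G(F)$ on $\mathcal{H}(G)$. Every class is fixed by a congruence subgroup, so the action extends to a smooth action of $G(\Af)$. Let $s\in G(F)$ act by $-1$ on $eD$ and by $1$ on $e^\perp$. It commutes with $G_e$. By proposition \ref{inj} it acts trivially on $\mathcal{H}(G)$.

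At every finite place $w$ the group $G$ is isotropic, so a proper normal subgroup of $G(F_w)$ is central. The closed normal subgroup of $G(\Af)$ generated by $s$ thus contains every $G(F_w)$ and is the whole group. Hence $G(F)$ acts trivially on $\mathcal{H}(G)$. In other words, every continuous homomorphism $C(G)\to\Z/\ell$ factors through the largest quotient of $C(G)$ on which $G(F)$ acts trivially. As $G(F)$ is perfect (\cite{PlR}, chapter 9), this quotient is dual to the metaplectic kernel (cf.\ \cite{PR2}). By the main theorem of \cite{PR1}, the order of the metaplectic kernel divides the number of roots of unity in $F$, which is $2$. We conclude that $\mathcal{H}(G)=0$ for every odd prime $\ell$.

Thus the kernel of a homomorphism from a congruence subgroup to $\Z/\ell$ is again a congruence subgroup. Groups of odd order are solvable, and $H_1(\Gamma,\Z)$ is finite by property (T). This proves the following theorem.

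\begin{thm}
Let $n\geq5$, let $\Gamma\subset G(F)$ be a congruence subgroup, and let $K$ be its closure in $G(\Af)$. Every homomorphism from $\Gamma$ to a finite group of odd order extends continuously to $K$. In particular $C(G)$ has no nontrivial finite quotient of odd order, and
\[
H_1(\Gamma,\Z)\otimes\Z[\tfrac12]\simeq\bigl(K/\overline{[K,K]}\bigr)\otimes\Z[\tfrac12]\,.
\]
\end{thm}

\end{document}
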